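\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}

\begin{abstract}
We show that a complete Ricci flow with non-negative Ricci curvature is a retraction up to an error $C\sqrt{nt}$: the time-$t$-slice embeds almost isometrically in the initial manifold, and the flow maps the initial manifold onto this copy. No upper curvature bound or non-collapsing is assumed. As an application, we prove the estimate $|d_t-d_0|\le C\sqrt t$ on bounded sets, in all dimensions, from a lower Ricci bound along the flow and the volume of one initial ball. We also prove a splitting theorem for lines with additive error.
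\end{abstract}

\title[Distance distortion via heat kernel retractions]{Distance distortion under a lower Ricci bound via heat kernel retractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction and main results}

Ricci flows on open manifolds with unbounded curvature are usually constructed as local limits of other flows. Such a limit may lose completeness, because distances can shrink arbitrarily fast along the approximating flows. For example, Lai \cite{Lai} used singular Ricci flows to flow any complete 3-manifold with $\Ric\ge0$, but her construction does not show that the flow is complete. Chau and Martens \cite{CM} later obtained completeness under a volume growth assumption.

The classical lower bounds for distances, due to Hamilton \cite{Ham} and Perelman \cite{Per}, require an upper bound on the Ricci curvature. Bamler and Zhang \cite{BZ} replaced it by bounds on the scalar curvature and the entropy, and \cite{DD} treats complete flows with bounded scalar curvature. In existence problems, however, it is a lower curvature bound that is given, and in collapsed regions there is no uniform upper bound.

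In this paper we describe how distances change when only a lower Ricci bound is known. We call a smooth Ricci flow on a connected manifold \emph{complete} if all its time-slices are complete. Its curvature may be unbounded.

\begin{theorem}[Retraction theorem]\label{t: retraction}
Let $(M^n,g(t))_{t\in[0,T]}$ be a complete Ricci flow with $\Ric\ge-K$, $K\ge0$. Let $0\le s<t\le T$ and $\tau=t-s$, and suppose $K\tau\le1$. Then there is a map $\Pi:M\to M$ such that for all $x,x'\in M$,
\begin{gather}
d_t(x,\Pi x)\le17\sqrt{n\tau},\label{e: a}\\
e^{-K\tau}d_t(x,x')-34\sqrt{n\tau}\le d_s(\Pi x,\Pi x')\le d_t(x,x')+7\sqrt{n\tau}.\label{e: b}
\end{gather}
\end{theorem}

Suppose $K=0$ and ignore errors of size $\sqrt{n\tau}$. Then $\Pi$ is an isometric embedding of the later slice in the earlier one, and the identity map $(M,d_s)\to(M,d_t)$ is a 1-Lipschitz left inverse. So at scales above $\sqrt{n\tau}$, the flow leaves a convex subset unchanged and retracts everything else onto it.

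This subset can be a proper one. Under the cigar soliton of width $\epsilon$, the distance from the tip to a far point drops by an amount comparable to $t/\epsilon$. Our next result shows that such behavior requires collapse.

\begin{theorem}\label{t: distortion}
For any $n\ge2$, $v>0$ and $A\ge1$, there are $T_0(n,v)>0$ and $C(n,v,A)$ such that the following holds. Let $(M^n,g(t))_{t\in[0,T]}$ be a complete Ricci flow with $\Ric\ge-1$, and suppose $\vol_0B_0(p,1)\ge v$ for some $p\in M$. Then
\begin{enumerate}
\item $\vol_tB_t(p,1)\ge v/2$ for all $t\le\min\{T,T_0\}$;
\item for all $x,x'\in B_0(p,A)$ and $t\in[0,T]$,
\[
d_0(x,x')-C\sqrt t\le d_t(x,x')\le e^td_0(x,x');
\]
\item $B_t(p,A-C\sqrt t)\subset B_0(p,A)$ for all $t\in[0,T]$.
\end{enumerate}
\end{theorem}

The closest earlier results are those of Simon and Topping \cite{ST1,ST2}. They proved these conclusions, in a local form, under the additional hypothesis $|\Rm|\le c/t$ and with constants depending on $c$. In dimension 3 they derived this hypothesis from the others. That is impossible in dimension $n\ge4$, as one sees by scaling down the Eguchi--Hanson metric. The rate $\sqrt t$ is attained by expanding solitons coming out of non-flat 2-dimensional cones.

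For non-negative Ricci curvature the estimate becomes global.

\begin{cor}\label{c: AVR}
Let $(M^n,g(t))_{t\in[0,T]}$ be a complete Ricci flow with $\Ric\ge0$. Then the asymptotic volume ratio $\theta$ of $g(t)$ does not depend on $t$. If $\theta>0$, then on all of $M\times M$,
\[
d_0-C(n,\theta)\sqrt t\le d_t\le d_0.
\]
\end{cor}

For bounded curvature, the constancy of $\theta$ is due to Yokota \cite{Yok}.

Theorem \ref{t: retraction} also applies at collapsing singularities. Let $(M,g(t))_{t\in[0,T)}$, $T<\infty$, be a compact Ricci flow with $\Ric\ge-K$. Since $e^{-Kt}d_t$ is non-increasing, $d_t$ converges to a pseudometric $d_T$. Let $X_T$ be the associated metric space.

\begin{cor}\label{c: singular}
If $\vol_tM\le C(T-t)^\alpha$ for some $C,\alpha>0$, then $X_T$ has upper Minkowski dimension at most $n-2\alpha$.
\end{cor}

Equality holds for the product of a shrinking sphere and a flat torus.

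Because of the additive errors, the estimates above carry a line in one time-slice only to a \emph{rough line} in another. By this we mean a map $c:\mathbb R\to M$ with
\[
\sup_{a,b\in\mathbb R}\big|d(c(a),c(b))-|a-b|\big|<\infty.
\]
The Cheeger--Gromoll theorem \cite{CG} fails for rough lines, see Remark \ref{r: KW}. Our last result restores it under the condition $\Ric_2\ge0$, which means that $\sec(e_0,e_1)+\sec(e_0,e_2)\ge0$ for all orthonormal $e_0,e_1,e_2$. This condition holds on every weakly PIC1 manifold \cite{Top}. Its topological consequences were recently studied in \cite{K2}.

\begin{theorem}\label{t: splitting}
Let $(M^n,g)$, $n\ge4$, be complete with $\Ric_2\ge0$. If $M$ contains a rough line, then $M$ is isometric to a product $\mathbb R\times N$.
\end{theorem}

Our results on Ricci flow are a priori estimates, and the lower Ricci bound is assumed at all times. They fall short of an existence theorem. In particular, we do not decide whether every complete weakly PIC1 manifold admits a complete Ricci flow, which is the higher dimensional form of the problem studied in \cite{Lai}.

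The point $\Pi x$ is an $H_n$-center of $(x,t)$ in the sense of Bamler \cite{Bam}, and the upper bound in \eqref{e: b} is his variance estimate. The main issue is \eqref{e: a}. A center can be very far from $x$ at time $s$, as in the cigar. We show that it is always close to $x$ at time $t$. The reason is that the fixed function $d_t(x,\cdot)$ is uniformly Lipschitz at all earlier times, so Nash's moment argument \cite{Nash} bounds its average by the Fisher information of the heat kernel. Theorem \ref{t: distortion} then follows because a non-collapsed Ricci limit space cannot be a proper subspace of another one of the same dimension.

Section \ref{s: prelim} fixes notation and lists the facts that we use about limit spaces. In Section \ref{s: heat} we prove the heat kernel estimates for flows with unbounded curvature. Theorem \ref{t: retraction} and Corollary \ref{c: singular} are proved in Section \ref{s: retraction}, Theorem \ref{t: distortion} and Corollary \ref{c: AVR} in Section \ref{s: distortion}, and Theorem \ref{t: splitting} in Section \ref{s: splitting}.

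\section{Preliminary}\label{s: prelim}

\subsection{Conventions}
Throughout, $n\ge2$. We write $d_t$, $B_t$ and $\vol_t$ for the distance, the balls and the volume measure of $g(t)$, and $R$ for the scalar curvature. If $\Ric\ge-K$, then $R\ge-nK$ and
\begin{equation}\label{e: monotone}
d_t\le e^{K(t-s)}d_s\qquad\text{for } s\le t.
\end{equation}
So on a complete flow the balls $B_t(x,r)$, $t\in[0,T]$, lie in one compact set. Hence $d_t$ and $\vol_tB_t(x,r)$ are continuous in $t$. Following \cite{Bam}, we put
\[
H_n=\tfrac{1}{2}(n-1)\pi^2+4,\qquad\text{so that}\qquad 4n\le H_n\le5n.
\]

\subsection{The minimal heat kernel}
Exhaust $M$ by connected, relatively compact smooth domains $\Omega_j$, with $\Omega_j=M$ if $M$ is compact. Let $G_j(x,t;y,s)$, $s<t$, be the Dirichlet fundamental solution of $\partial_t-\Delta_{g(t)}$ on $\Omega_j$. In the variables $(y,s)$ it solves the conjugate heat equation $(-\partial_s-\Delta+R)G_j=0$.

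By the maximum principle, $G_j$ increases with $j$ and has integral at most $1$ in $y$. By interior parabolic estimates, $G=\lim_jG_j$ is a smooth positive solution of the conjugate heat equation on $M\times[0,t)$. Put
\[
d\nu_{x,t;s}=G(x,t;\cdot,s)\,d\vol_s.
\]
This measure has mass at most $1$ and dominates each Dirichlet kernel. So for any bounded continuous function $\phi$,
\begin{equation}\label{e: delta}
\int\phi\,d\nu_{x,t;s}\to\phi(x)\qquad\text{as } s\nearrow t,\text{ or as } t\searrow s.
\end{equation}
For $t>s$, this integral is a limit of uniformly bounded solutions of the heat equation. It is therefore smooth in $(x,t)$.

\subsection{Ricci limit spaces}
By a \emph{limit space} we mean a pointed Gromov--Hausdorff limit $(X,x)$ of complete $n$-manifolds $(M_i,g_i,x_i)$ with $\Ric\ge-1$. We call it \emph{non-collapsed} if $\vol B(x_i,1)$ does not tend to zero. We use the following results of Colding \cite{Col} and Cheeger--Colding.

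\begin{theorem}\label{t: CC}
Let $(X,x)$ be a limit space.
\begin{enumerate}
\item $\vol B(x_i,r)\to\HH^n(B(x,r))$ for all $r>0$. In particular, $X$ is non-collapsed if and only if $\HH^n(X)>0$, and then every ball has positive measure \cite[Theorems 3.1 and 5.9]{CC1}.
\item If $X$ is non-collapsed, there is a closed set $S_X$ with $\HH^{n-1}(S_X)=0$ such that $X\setminus S_X$ is a topological $n$-manifold without boundary \cite[Sections 5, 6 and Appendix 1]{CC1}.
\item If $X$ is non-collapsed and $E\subset X$ is closed with $\HH^{n-1}(E)=0$, then $X\setminus E$ is connected \cite[Theorem 3.9]{CC2}.
\end{enumerate}
\end{theorem}

\section{Heat kernel estimates without curvature bounds}\label{s: heat}

In this section $(M,g(\cdot))$ is a complete Ricci flow on $[0,T]$ with $\Ric\ge-K$ and $KT\le1$. The main result is Proposition \ref{p: drift}.

Fix $(x,t)$ with $t>0$. We use the backward time $\tau=t-s\in(0,t]$ and write $u=e^{-f}=G(x,t;\cdot,t-\tau)$. For compact flows, estimates of the following kind are due to Cao \cite{Cao} and Kuang--Zhang \cite{KZ}. We localize them by the method of Li and Yau \cite{LY}. In backward time, this needs only a lower Ricci bound.

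\begin{lem}\label{l: Harnack}
The function $P=2\Delta f-|\nabla f|^2+R$ satisfies $P\le\frac{2n}{\tau}+nK$.
\end{lem}

\begin{proof}
We start from Perelman's pointwise identity (see \cite{Per,Cao,KZ})
\[
\partial_\tau P=\Delta P-2\langle\nabla f,\nabla P\rangle-2|\Ric+\nabla^2f|^2.
\]
Let $Q=P-nK$. Then $2(R+\Delta f)=P+R+|\nabla f|^2\ge Q+|\nabla f|^2$. So wherever $Q>0$,
\begin{equation}\label{e: Q}
\partial_\tau Q\le\Delta Q-2\langle\nabla f,\nabla Q\rangle-\frac{Q^2}{2n}-\frac{Q|\nabla f|^2}{n}.
\end{equation}

Let $\chi$ be a smooth non-increasing function which equals $1$ on $(-\infty,1]$, vanishes on $[2,\infty)$, and satisfies $\chi'^2\le C\chi$. For $A\ge3$ put
\[
\eta(y,\tau)=\chi\big(A^{-1}e^{K\tau}d_{t-\tau}(x,y)\big).
\]
By \eqref{e: monotone}, $\eta$ is non-increasing in $\tau$, and so it is supported in $\overline{B_t(x,2A)}$. Where $\eta>0$, the Laplacian comparison theorem gives, in the barrier sense,
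\begin{equation}\label{e: eta}
-\Delta\eta+(n+2)\frac{|\nabla\eta|^2}{\eta}\le\frac{C(n,K)}{A}.
\end{equation}

Fix $\epsilon\in(0,t)$ and let $\sigma=\tau-\epsilon$. Suppose $\sigma\eta Q$ has a positive maximum on $M\times[\epsilon,t]$, attained at $(y_1,\tau_1)$. Near this point and for $\tau\le\tau_1$, replacing $\eta$ by $\eta(\cdot,\tau_1)$ can only decrease the product. By Calabi's trick we may also assume that $\eta(\cdot,\tau_1)$ is smooth near $y_1$. So at $(y_1,\tau_1)$ we have
\[
\partial_\tau(\sigma Q)\ge0,\qquad\eta\nabla Q=-Q\nabla\eta,\qquad\Delta(\eta Q)\le0.
\]
The last two relations imply
\begin{align*}
\eta\Delta Q&\le Q\Big(-\Delta\eta+\frac{2|\nabla\eta|^2}{\eta}\Big),\\
-2\eta\langle\nabla f,\nabla Q\rangle&=2Q\langle\nabla f,\nabla\eta\rangle\le\frac{\eta Q|\nabla f|^2}{n}+\frac{nQ|\nabla\eta|^2}{\eta}.
\end{align*}
Together with \eqref{e: Q} and \eqref{e: eta}, this gives
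\[
0\le\eta\,\partial_\tau(\sigma Q)\le Q\Big(1+\frac{C\sigma}{A}-\frac{\sigma\eta Q}{2n}\Big).
\]
Hence $\sigma\eta Q\le2n(1+Ct/A)$ on $M\times[\epsilon,t]$. Now let $A\to\infty$ and $\epsilon\to0$.
\end{proof}

The next bound is known for compact flows, see \cite[Section 5]{Bam}.

\begin{lem}[Fisher information]\label{l: Fisher}
$\displaystyle\int_M|\nabla f|^2\,d\nu_{x,t;t-\tau}\le\frac{4n}{\tau}$.
\end{lem}

\begin{proof}
Write $\nu=\nu_{x,t;t-\tau}$. Let $\phi:M\to[0,1]$ be Lipschitz with compact support, and put $I_\phi=\int\phi^2|\nabla f|^2\,d\nu$. Integration by parts gives
\[
I_\phi=\int\phi^2(P-R)\,d\nu+4\int\phi\langle\nabla\phi,\nabla f\rangle\,d\nu.
\]
Since $\nu(M)\le1$, Lemma \ref{l: Harnack} shows that
\[
I_\phi\le\frac{2n}{\tau}+2nK+4\|\nabla\phi\|_\infty\sqrt{I_\phi}.
\]
By completeness we can let $\phi\nearrow1$ with $\|\nabla\phi\|_\infty\to0$. The lemma follows, as $K\le1/\tau$.
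\end{proof}

\begin{prop}[First moment in the final metric]\label{p: drift}
For $s<t$, the measure $\nu_{x,t;s}$ is a probability measure, and
\[
\int_Md_t(x,y)\,d\nu_{x,t;s}(y)\le4e\sqrt{n(t-s)}.
\]
\end{prop}

\begin{proof}
For $A>0$ let $\phi=(A-d_t(x,\cdot))_+$. This function has compact support and does not depend on $\tau$. By \eqref{e: monotone}, it is $e$-Lipschitz with respect to each $g(t-\tau)$. We have $\partial_\tau(u\,d\vol_{t-\tau})=\Delta u\,d\vol_{t-\tau}$. So by Lemma \ref{l: Fisher} and the Cauchy--Schwarz inequality,
\[
\Big|\frac{d}{d\tau}\int\phi\,d\nu_{x,t;t-\tau}\Big|=\Big|\int\langle\nabla\phi,\nabla f\rangle\,d\nu_{x,t;t-\tau}\Big|\le2e\sqrt{\frac n\tau}.
\]
Integrating in $\tau$ and using \eqref{e: delta}, we get
\begin{equation}\label{e: phi}
\int\phi\,d\nu_{x,t;s}\ge A-4e\sqrt{n(t-s)}.
\end{equation}
Since $\phi\le A$, dividing by $A$ and letting $A\to\infty$ shows that $\nu_{x,t;s}(M)=1$. Then \eqref{e: phi} reads
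\[
\int\min\{d_t(x,\cdot),A\}\,d\nu_{x,t;s}\le4e\sqrt{n(t-s)},
\]
and we conclude by monotone convergence.
\end{proof}

The last lemma is due to Bamler \cite[Section 3]{Bam}. We repeat his argument to check that it needs no curvature bound.

\begin{lem}[Variance]\label{l: variance}
For all $x,x'\in M$ and $s<t$,
\[
\iint d_s^2(y,y')\,d\nu_{x,t;s}(y)\,d\nu_{x',t;s}(y')\le d_t^2(x,x')+H_n(t-s).
\]
\end{lem}

\begin{proof}
Let $\square=\partial_t-\Delta_x-\Delta_{x'}$. We claim that at each point $(x,x',t)$ the function $d^2$ has a smooth upper barrier $\Phi$ with $\square\Phi\ge-H_n$ at that point. If $x=x'$, then $d^2$ itself is smooth nearby, and $\square d^2=-4n$ at the point.

Otherwise let $\gamma:[0,\ell]\to M$ be a minimizing $g(t)$-geodesic from $x$ to $x'$. Extend small vectors $V\in T_xM$ and $V'\in T_{x'}M$ to parallel fields along $\gamma$. Let $L(\exp_xV,\exp_{x'}V',t')$ be the $g(t')$-length of the curve
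\[
r\mapsto\exp_{\gamma(r)}\Big(\cos\frac{\pi r}{2\ell}\,V(r)+\sin\frac{\pi r}{2\ell}\,V'(r)\Big),
\]
where $\exp$ refers to $g(t)$. Then $L$ is a smooth upper barrier for $d$. At $(x,x',t)$ the variation formulas give $|\nabla_xL|=|\nabla_{x'}L|=1$ and
\[
\partial_tL=-\int_\gamma\Ric(\gamma',\gamma'),\qquad(\Delta_x+\Delta_{x'})L=\frac{(n-1)\pi^2}{4\ell}-\int_\gamma\Ric(\gamma',\gamma').
\]
So $\square L^2=-H_n$ there, which proves the claim.

Now let $\psi\in C_c(\Omega_j\times\Omega_j)$ with $0\le\psi\le d_s^2$, and put
\[
w(x,x',t)=\iint\psi(y,y')\,G_j(x,t;y,s)\,G_j(x',t;y',s)\,d\vol_s(y)\,d\vol_s(y').
\]
This function is continuous on $\overline\Omega_j\times\overline\Omega_j\times[s,T]$. It solves $\square w=0$, equals $\psi$ at time $s$, and vanishes on the lateral boundary. For $\epsilon>0$, the function
\[
d_t^2+H_n(t-s)+\epsilon(1+t-s)-w
\]
is positive on the parabolic boundary. At a first zero, the barrier would satisfy $\square\Phi+H_n+\epsilon\le0$, contrary to the claim. So $w\le d_t^2+H_n(t-s)$. The lemma follows by letting $j\to\infty$ and then $\psi\nearrow d_s^2$.
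\end{proof}

\section{Retraction theorem}\label{s: retraction}

In this section we prove Theorem \ref{t: retraction} and draw two consequences which allow collapse. Recall from \cite{Bam} that $(z,s)$ is an \emph{$H_n$-center} of $(x,t)$ if
\begin{equation}\label{e: center}
\int d_s^2(z,\cdot)\,d\nu_{x,t;s}\le H_n(t-s).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t: retraction}]
Restrict the flow to $[s,t]$, so that Section \ref{s: heat} applies, and write $\nu_x=\nu_{x,t;s}$. By Lemma \ref{l: variance} with $x'=x$, the $\nu_x$-average over $z$ of the left side of \eqref{e: center} is at most $H_n\tau$. So an $H_n$-center $(z,s)$ of $(x,t)$ exists. Choose one and put $\Pi x=z$.

For every $y$ we have $d_t(x,\Pi x)\le d_t(x,y)+e\,d_s(y,\Pi x)$. We integrate this against $\nu_x$ and use Proposition \ref{p: drift}:
\[
d_t(x,\Pi x)\le4e\sqrt{n\tau}+e\sqrt{H_n\tau}\le e(4+\sqrt5)\sqrt{n\tau}\le17\sqrt{n\tau}.
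\]
This is \eqref{e: a}. It implies
\[
d_t(x,x')\le34\sqrt{n\tau}+d_t(\Pi x,\Pi x')\le34\sqrt{n\tau}+e^{K\tau}d_s(\Pi x,\Pi x'),
\]
which gives the lower bound in \eqref{e: b}.

For the upper bound, integrate
\[
d_s(\Pi x,\Pi x')\le d_s(\Pi x,y)+d_s(y,y')+d_s(y',\Pi x')
\]
against $\nu_x\otimes\nu_{x'}$. By Lemma \ref{l: variance},
\[
d_s(\Pi x,\Pi x')\le2\sqrt{H_n\tau}+\sqrt{d_t^2(x,x')+H_n\tau}\le d_t(x,x')+7\sqrt{n\tau}.\qedhere
\]
\end{proof}

From now on, $\Pi_t$ denotes such a map for $s=0$. The errors disappear in the limit $t\to0$.

\begin{cor}\label{c: limit}
Let $(M_i,g_i(t))_{t\in[0,t_i]}$ be complete $n$-dimensional Ricci flows with $\Ric\ge-1$ and $t_i\to0$. Let $x_i\in M_i$, and suppose $d_0(x_i,\Pi_{t_i}x_i)\to\delta<\infty$. After passing to a subsequence, let $(X,x)$ and $(Y,y)$ be the limits of $(M_i,g_i(0),x_i)$ and $(M_i,g_i(t_i),x_i)$.

Then there are a distance preserving map $\iota:Y\to X$ and a 1-Lipschitz map $\rho:X\to Y$ such that
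\[
\rho\circ\iota=\mathrm{id}_Y,\qquad\rho(x)=y,\qquad d(x,\iota(y))=\delta.
\]
\end{cor}

\begin{proof}
By \eqref{e: b}, the distortion of $\Pi_{t_i}:(M_i,d_{t_i})\to(M_i,d_0)$ tends to zero on bounded sets. These maps move the base points by a bounded amount. The identity maps $(M_i,d_0)\to(M_i,d_{t_i})$ are $e^{t_i}$-Lipschitz and preserve the base points. Since $X$ and $Y$ are proper, the Arzel\`a--Ascoli argument gives subsequential limits $\iota$ and $\rho$ of these maps, with uniform convergence on bounded sets. Finally, \eqref{e: a} gives $\rho\circ\iota=\mathrm{id}_Y$.
\end{proof}

In particular, if $\Ric\ge0$, then every asymptotic cone of $g(t)$ is a 1-Lipschitz retract of an asymptotic cone of $g(0)$.

\begin{proof}[Proof of Corollary \ref{c: singular}]
We use Bamler's volume bound at $H_n$-centers \cite[Theorem 6.2]{Bam}, together with the lower bound for the Nash entropy by Perelman's $\mu$-functional \cite[Section 5]{Bam}. They give a constant $\kappa>0$, depending on the flow, such that
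\begin{equation}\label{e: kappa}
\vol_sB_s\big(z,\sqrt{2H_n(t-s)}\big)\ge\kappa(t-s)^{n/2}
\end{equation}
whenever $T/2\le s<t<T$ and $(z,s)$ is an $H_n$-center of a point at time $t$.

Let $r>0$ be small, and let $x_1,\dots,x_N\in M$ be $r$-separated for $d_T$. Put $c=10^{-5}/n$ and $s=T-cr^2$. For $t\in(s,T)$ we have $d_t(x_i,x_j)\ge e^{-K(T-t)}r$ when $i\ne j$. So \eqref{e: b} gives
\[
d_s(\Pi x_i,\Pi x_j)\ge e^{-1}r-34\sqrt{nc}\,r\ge r/4.
\]
The balls in \eqref{e: kappa} around the points $\Pi x_i$ have radius at most $r/100$, so they are disjoint. Letting $t\nearrow T$, we get
\[
N\kappa(cr^2)^{n/2}\le\vol_sM\le C(cr^2)^\alpha.
\]
Hence $N\le C'r^{-(n-2\alpha)}$.
\end{proof}

\section{Distance distortion for non-collapsed flows}\label{s: distortion}

In this section we prove Theorem \ref{t: distortion}. First, Lemma \ref{l: onto} shows that the retraction in Corollary \ref{c: limit} is trivial when $Y$ is non-collapsed. Then a continuity argument in time shows that $\Pi_tx$ is close to $x$ in the initial metric as well.

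\begin{lem}\label{l: onto}
Let $X$ and $Y$ be limit spaces of $n$-manifolds, with $Y$ non-collapsed. Then any distance preserving map $\iota:Y\to X$ is surjective.
\end{lem}

\begin{proof}
Since $\HH^n(X)\ge\HH^n(Y)>0$, the space $X$ is non-collapsed. Since $Y$ is complete, $\iota$ maps closed sets to closed sets. So $E=S_X\cup\iota(S_Y)$ is closed, and $\HH^{n-1}(E)=0$. By Theorem \ref{t: CC}, $X\setminus E$ is a connected $n$-manifold which is dense in $X$.

The set $Y\setminus\iota^{-1}(E)$ is a non-empty $n$-manifold, and $\iota$ maps it continuously and injectively into $X\setminus E$. Its image $\iota(Y)\setminus E$ is open by invariance of domain. It is also closed in $X\setminus E$, so it equals $X\setminus E$. Thus $\iota(Y)$ is dense and closed in $X$.
\end{proof}

\begin{lem}\label{l: gap}
For any $w>0$ there is $\Lambda=\Lambda(n,w)\ge8\sqrt{H_n}$ such that the following holds. Let $(M^n,g(\cdot))$ be a complete Ricci flow on $[0,t]$ with $\Ric\ge-r^{-2}$, where $r\ge\Lambda\sqrt t$. If $\vol_tB_t(x,r)\ge wr^n$, then
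\[
d_0(x,\Pi_tx)\notin[r/4,r].
\]
\end{lem}

\begin{proof}
Suppose not. After scaling to $r=1$, we obtain a sequence as in Corollary \ref{c: limit}, with $\delta\in[1/4,1]$ and $Y$ non-collapsed. By Lemma \ref{l: onto}, $x=\iota(y')$ for some $y'\in Y$. Then $y'=\rho(\iota(y'))=\rho(x)=y$. So $\delta=d(x,\iota(y))=0$, a contradiction.
\end{proof}

\begin{prop}\label{p: center}
Let $\Lambda=\Lambda(n,w)$ and $t_1\le\Lambda^{-2}$. Let $(M^n,g(t))_{t\in[0,t_1]}$ be a complete Ricci flow with $\Ric\ge-1$, and let $x\in M$. Suppose $\vol_tB_t(x,r)\ge wr^n$ for all $r\le1$ and $t\le t_1$. Then
\[
d_0(x,\Pi_{t_1}x)\le\Lambda\sqrt{t_1}.
\]
\end{prop}

\begin{proof}
Fix $r=\Lambda\sqrt{t_1}\le1$, and for $t\in(0,t_1]$ put
\[
D(t)=\int\min\{d_0(x,\cdot),r\}\,d\nu_{x,t;0}.
\]
By Section \ref{s: prelim}, $D$ is continuous and $D(t)\to0$ as $t\to0$. The integrand is 1-Lipschitz for $d_0$, so \eqref{e: center} gives
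\begin{equation}\label{e: D}
\big|D(t)-\min\{d_0(x,\Pi_tx),r\}\big|\le\sqrt{H_nt}\le r/8.
\end{equation}
If $D(t)=r/2$ for some $t$, then $d_0(x,\Pi_tx)\in[3r/8,5r/8]$. This contradicts Lemma \ref{l: gap}. So $D(t_1)<r/2$, and \eqref{e: D} gives $d_0(x,\Pi_{t_1}x)<r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t: distortion}]
Let $t_*$ be the largest time in $[0,\min\{T,1\}]$ such that $\vol_tB_t(p,1)\ge v/2$ for all $t\le t_*$.

We first prove (2) and (3) for small $t\le t_*$. If $d_0(p,x)\le A$, then $d_t(p,x)\le eA$. So the Bishop--Gromov theorem gives $w=w(n,v,A)>0$ such that $\vol_tB_t(x,r)\ge wr^n$ for all $r\le1$ and $t\le t_*$. Let $\Lambda=\Lambda(n,w)$ and $C_A=2\Lambda+7\sqrt n$. By Proposition \ref{p: center} and \eqref{e: b},
\begin{equation}\label{e: two sided}
d_0(x,x')\le2\Lambda\sqrt t+d_0(\Pi_tx,\Pi_tx')\le d_t(x,x')+C_A\sqrt t
\end{equation}
for all $x,x'\in\overline{B_0(p,A)}$ and $t\le\min\{t_*,\Lambda^{-2}\}$. A path from $p$ which leaves $B_0(p,A)$ contains a point at $d_0$-distance $A$ from $p$. So for the same times,
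\begin{equation}\label{e: inclusion}
B_t(p,A-C_A\sqrt t)\subset B_0(p,A).
\end{equation}

Next we claim that $t_*\ge\min\{T,T_0\}$ for some $T_0(n,v)>0$. Otherwise there are flows $(M_i,g_i(t),p_i)$ satisfying the hypotheses, for which $t_i:=t_*$ tends to zero and $\vol_{t_i}B_{t_i}(p_i,1)=v/2$. For each $A$, the estimates \eqref{e: monotone}, \eqref{e: two sided} and \eqref{e: inclusion} hold at time $t_i$ for all large $i$. Hence, along a subsequence, $(M_i,g_i(0),p_i)$ and $(M_i,g_i(t_i),p_i)$ have the same limit $(X,p)$. Applying Theorem \ref{t: CC}(1) to both sequences gives
\[
v\le\HH^n(B(p,1))=v/2,
\]
which is impossible. This proves the claim, and with it assertion (1).

Assertions (2) and (3) are now proved for $t\le t_A:=\min\{T_0,\Lambda^{-2}\}$. For $t\ge t_A$ they follow from \eqref{e: monotone} if we take $C\ge2A/\sqrt{t_A}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c: AVR}]
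Let $\theta(t)=\lim_{r\to\infty}\vol_tB_t(x,r)/(\omega_nr^n)$, and consider the rescaled flows $g_\lambda(t)=\lambda^{-2}g(\lambda^2t)$ as $\lambda\to\infty$.

If $\theta(0)=0$, then every asymptotic cone of $g(0)$ has zero $\HH^n$-measure. By Corollary \ref{c: limit}, the same holds for $g(t)$. So $\theta(t)=0$.

Suppose $\theta(0)>0$, and fix $x,x'\in M$. For large $\lambda$, apply Theorem \ref{t: distortion}(2) to $g_\lambda$ with $p=x$, $A=1$ and $v=\omega_n\theta(0)$. Scaling back, we get $d_t(x,x')\ge d_0(x,x')-C\sqrt t$. Also $d_t\le d_0$. So $g(0)$ and $g(t)$ have the same asymptotic cones, and $\theta(t)=\theta(0)$ by Theorem \ref{t: CC}(1).
\end{proof}

\section{Splitting along rough lines}\label{s: splitting}

In this section we prove Theorem \ref{t: splitting}. The two ends of a rough line give two Busemann type functions. Their sum is subharmonic and bounded above, but it need not attain its supremum. The idea is to trace its Hessian over only two directions, so that a barrier of sub-logarithmic growth becomes available, as in the Liouville theorem on $\mathbb R^2$.

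Suppose $\Ric_2\ge0$. Then $\Ric\ge0$. Moreover, where a distance function $\varrho=d(q,\cdot)$ is smooth, the second variation formula gives
\begin{equation}\label{e: Hessian}
\nabla^2\varrho(\nabla\varrho,\cdot)=0,\qquad\nabla^2\varrho(e_1,e_1)+\nabla^2\varrho(e_2,e_2)\le2/\varrho
\end{equation}
for all orthonormal $e_1,e_2$ perpendicular to $\nabla\varrho$.

\begin{proof}[Proof of Theorem \ref{t: splitting}]
Let $c$ be a rough line with additive error $D$, and let $p=c(0)$. Along a subsequence $j\to\infty$, the functions $d(p,c(\pm j))-d(\cdot,c(\pm j))$ converge locally uniformly to 1-Lipschitz functions $\beta_\pm$. Put $\beta=\beta_++\beta_-$. Then $\beta(p)=0$, and $\beta\le3D$ by the triangle inequality.

For any $x$, limits of minimizing geodesics from $x$ to $c(\pm j)$ give rays $\sigma_\pm$ from $x$ with $\beta_\pm(\sigma_\pm(\ell))=\beta_\pm(x)+\ell$. So for each $\ell>0$,
\[
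b_\pm=\beta_\pm(x)+\ell-d(\cdot,\sigma_\pm(\ell))
\]
is a smooth lower barrier for $\beta_\pm$ at $x$. In particular, $\beta$ is subharmonic in the barrier sense.

We claim that $\beta$ is constant. Suppose not. By the strong maximum principle,
\[
m:=\max_{\overline{B(p,1)}}\beta<\sup_M\beta.
\]
For $r\ge1$ and $\epsilon\in(0,1)$, let $\varphi(r)=\epsilon\log(1+\log r)$. Then $\varphi(1)=0$, $\varphi(r)\to\infty$ as $r\to\infty$, and
\begin{equation}\label{e: barrier}
0<\varphi'<1,\qquad\varphi''+\varphi'/r<0.
\end{equation}
For small $\epsilon$, the function $\beta-\varphi(d(p,\cdot))$ exceeds $m$ somewhere on $M\setminus B(p,1)$. It tends to $-\infty$ at infinity. So it attains its maximum at a point $x$ with $r:=d(p,x)>1$.

Let $q$ be the point at a small distance $\delta$ from $p$ on a minimizing geodesic from $p$ to $x$. Then $\varrho=d(q,\cdot)$ is smooth near $x$, and $b_++b_--\varphi(\delta+\varrho)$ has a local maximum at $x$. At $x$, write $v_\pm=\nabla b_\pm$ and $\xi=\nabla\varrho$. These are unit vectors, and
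\[
v_++v_-=\varphi'(r)\,\xi.
\]
So they lie in a 2-plane $\Sigma$, and $\langle\xi,v_+\rangle=\langle\xi,v_-\rangle=a$, where $a=\varphi'(r)/2$. Hence there are unit vectors $w_\pm\in\Sigma$, perpendicular to $v_\pm$, with
\[
\xi=av_\pm+\sqrt{1-a^2}\,w_\pm.
\]
Since $\dim\Sigma^\perp=n-2\ge2$, by \eqref{e: Hessian} there is a unit vector $\zeta\perp\Sigma$ with $\nabla^2\varrho(\zeta,\zeta)\le1/(r-\delta)$.

For a smooth function $F$ near $x$, put
\[
\mathcal LF=\nabla^2F(\xi,\xi)+(1-a^2)\nabla^2F(\zeta,\zeta).
\]
By \eqref{e: Hessian} and the choice of $\zeta$,
\begin{gather*}
\mathcal Lb_\pm=(1-a^2)\big(\nabla^2b_\pm(w_\pm,w_\pm)+\nabla^2b_\pm(\zeta,\zeta)\big)\ge-\frac2\ell,\\
\mathcal L\big(\varphi(\delta+\varrho)\big)\le\varphi''(r)+\frac{\varphi'(r)}{r-\delta}.
\end{gather*}
Since $x$ is a local maximum, we get $-4/\ell\le\varphi''(r)+\varphi'(r)/(r-\delta)$. Letting $\ell\to\infty$ and $\delta\to0$, this contradicts \eqref{e: barrier}. So $\beta\equiv0$.

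Now let $\sigma_\pm$ be the rays from $p$. Since $\beta_+=-\beta_-$,
\[
d(\sigma_+(\ell),\sigma_-(\ell))\ge\beta_+(\sigma_+(\ell))-\beta_+(\sigma_-(\ell))=2\ell.
\]
So the two rays form a line, and $M$ splits by \cite{CG}.
\end{proof}

\begin{cor}
Let $(M^n,g(t))_{t\in[0,T]}$, $n\ge4$, be a complete Ricci flow with $\Ric_2\ge0$. Suppose $g(t_0)$ contains a rough line. Then $g(t)$ splits off a line for all $t\le t_0$. If the volume growth is Euclidean, this holds for all $t\in[0,T]$.
\end{cor}

\begin{proof}
Let $c$ be a rough line for $g(t_0)$. For $t<t_0$, Theorem \ref{t: retraction} with $K=0$ shows that $\Pi\circ c$ is a rough line for $g(t)$. If the volume growth is Euclidean, then $c$ is a rough line for every $g(t)$ by Corollary \ref{c: AVR}. Now apply Theorem \ref{t: splitting}.
\end{proof}

\begin{remark}\label{r: KW}
Theorem \ref{t: splitting} fails under $\Ric>0$, by a warped product of the kind used by Kasue and Washio \cite{KW}. Give $N=\mathbb R^{10}$ the metric $dr^2+\psi^2g_{S^9}$ with $\psi=\frac12(r+\arctan r)$, and let $h=(1+r^2)^{-3/2}$. Then
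\[
\Ric_N\ge(1+r^2)^{-2},\qquad\Delta h<0,\qquad\nabla^2h\le12(1+r^2)^{-5/2}.
\]
So $g_N+(1+h/20)^2dz^2$ has positive Ricci curvature on $N\times\mathbb R$.

The axis $\{r=0\}$ is a rough line. Indeed, two of its points whose $z$-coordinates differ by $\ell$ are at distance at least $\ell$. They are joined by a translate of the curve $r=(1+\min\{z,\ell-z\})^{2/5}-1$, $z\in[0,\ell]$, whose length is at most $\ell+C$.
\end{remark}

\end{document}
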